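# Rankin–Selberg central values in almost every weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a Hecke cusp form $g$ of level one. We prove an asymptotic formula for the second moment of $L(1/2,f\otimes g)$ over the forms $f$ of a single weight $k$, for almost all $k$. We also prove that a positive proportion of these values are non-zero in almost all weight intervals of length $K^\alpha$, for every $\alpha>0$. Both problems previously required an average over $K^{1/3+\varepsilon}$ weights.

## 1. Introduction

Let $H_k$ be the set of normalized Hecke cusp forms of level one and weight $k$. Fix $g\in H_\ell$. Throughout, $k>\ell$ is even and implied constants may depend on $g$. Put $L_f=L(1/2,f\otimes g)$ and
$$\sum\nolimits^h_f\alpha_f=\frac{2\pi^2}{k-1}\sum_{f\in H_k}\frac{\alpha_f}{L(1,\mathrm{sym}^2f)},\qquad M(k;r)=\sum\nolimits^h_fL_f^2\lambda_f(r),\qquad M(k)=M(k;1).$$
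Let $p(k)$ be the proportion of $f\in H_k$ with $L_f\neq0$. The family has about $k/12$ members, while the conductor is of size $k^4$.

**Previous results.** Lau, Liu and Ye [LLY] bounded the average of $M(k)$ over intervals of length $K^{1/3+\varepsilon}$ near $K$. This gives the Weyl bound $M(k)\ll k^{1/3+\varepsilon}$, which is still the best exponent for a single weight. Blomer and Harcos [BH] proved asymptotic formulas for long averages over the weight and the critical line.

Wang and Wang [WW] evaluated $M(k;r)$ on average over intervals of length $K^{1/3+\varepsilon}$. They deduced a positive proportion of non-vanishing, which tends to $0$ with $\varepsilon$. They asked whether a positive proportion holds in intervals of length $K^{1/3}$, at least for almost all centres.

For the analogous fourth moment of $L(1/2,f)$, Jutila [J] and Humphries and Khan [HK] proved mean square upper bounds over unit spectral windows, with a loss of $K^\varepsilon$. I know of no earlier asymptotic formula for $M(k)$ in individual weights.

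**New results.** Put $c_g=16\pi^{-2}L(1,\mathrm{sym}^2g)$.

**Theorem 1.** We have
$$\sum_{k\le K}\big|M(k)-c_g(\log k)^3\big|^2=o\big(K(\log K)^6\big).$$
In particular $M(k)\sim c_g(\log k)^3$ along a set of even weights of density one.

**Theorem 2.**

(a) Let $0<\alpha\le1/3$ and $c<1-(1+\alpha/4)^{-3}$. There is $\eta>0$ with the following property. For every $L\in[K^\alpha,K^{1/3}]$, and all $x\in[K,2K]$ outside a set of measure $O(K^{1-\eta})$, at least a proportion $c$ of the forms of weight $x<k\le x+L$ have $L_f\ne0$.

(b) For $0<y<1$, the weights with $p(k)<y$ have upper density at most $2.02\,y/(1-y)$ among the even weights.

Part (a) answers the almost-all question of [WW], with proportion $21\%$ at length $K^{1/3}$, and replaces $1/3$ by any positive exponent. Part (b) is much easier: it needs only [WW] and Lemma 17.

**Theorem 3.**

(a) For fixed $h\in C_c^\infty(\mathbb R)$ and $L=K^{1/3}$, as $K\to\infty$ with no exceptions,
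$$\sum_kh\Big(\frac{k-K}{L}\Big)M(k)=\Big(\frac{c_g}2\int h+o(1)\Big)L(\log K)^3 .$$

(b) We have $\sum_{k\le K}\sum_{f\in H_k}L_f^6\ll K^{4+\varepsilon}$.

The main work is the following estimate. Let $\mathcal P_k(r)$ be the expected main term (2.1) and put $E(k;r)=M(k;r)-\mathcal P_k(r)$.

**Theorem 4.** Fix $0\le\rho<1/3$ and a real $w\in C_c^\infty((0,\infty))$. Put $S_r(\vartheta)=\sum_kw(k/K)E(k;r)e^{-ik\vartheta/2}$. Uniformly for $K^{-1/3}\le\delta\le\pi$ and $r\le K^\rho$,
$$\int_{-\delta}^{\delta}|S_r|^2\ll\delta^2rK^{1+\varepsilon},\qquad\int_{-\delta}^{\delta}|S_1|^2=o\big(\delta^2K(\log K)^6\big).$$

I obtain no rate in Theorem 1 and no asymptotic for a prescribed weight. A positive proportion in *every* interval of length $K^{1/3}$ remains open.

**Method.** We expand the integral of $g\,\bar g\,E\,E$, where $E$ is an Eisenstein series, in two ways. One expansion contains $M(k;r)$. The other contains the Maass coefficients of $g\bar g$ and of $EE$. This is the viewpoint of Bernstein–Reznikov [BR], Michel–Venkatesh [MV] and the conformal bootstrap [A].

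We bound these coefficients in mean square over unit windows by a self-improving inequality. This idea is Jutila's [J]. Our version loses no logarithm, is uniform in the level, and gives uniform integrability.

The resulting error has exactly the size of the main term. We beat it by using Hecke operators to show that $g\bar g$ and $EE$ live on almost disjoint parts of the spectrum. A decorrelation of this kind, proved by fractional moments, was used for the hyperbolic circle problem in [CCLR].

As usual $\varepsilon$ is arbitrarily small, $A$ is arbitrarily large, and $C$ denotes a constant independent of $A$. We write $\hat h(\xi)=\int h(\theta)e^{-i\xi\theta}d\theta$.

## 2. Results quoted from [WW]

Put $k_\pm=(k\pm(\ell-1))/2$ and $\Gamma_k(s)=(2\pi)^{-2s}\prod_\pm\Gamma(k_\pm+s)/\Gamma(k_\pm)$. The approximate functional equation reads
$$L_f=2\sum_n\frac{\lambda_f(n)\lambda_g(n)}{\sqrt n}V_k(n),\qquad V_k(y)=\frac1{2\pi i}\int_{(3)}y^{-s}\zeta(1+2s)\Gamma_k(s)e^{s^2}\frac{ds}s .$$
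For $k\asymp K$ and $y\gg1$ we have $k^iy^j\partial_k^i\partial_y^jV_k(y)\ll K^\varepsilon(1+y/K^2)^{-A}$. The main terms of the first and second moments are $\mathcal Q_k(r)=\lambda_g(r)r^{-1/2}(\Gamma_k'(0)+2\gamma-\log r)$ and
$$\mathcal P_k(r)=4\operatorname*{Res}_{s_2=0}\operatorname*{Res}_{s_1=0}\prod_{j=1}^2\frac{e^{s_j^2}\Gamma_k(s_j)\zeta(1+2s_j)}{s_j}\sum_{dq=r}\sum_n\frac{\lambda_g(nq)\lambda_g(nd)}{(nq)^{1/2+s_1}(nd)^{1/2+s_2}},\tag{2.1}$$
where the series is continued meromorphically. Thus $\partial_k^j\mathcal P_k(r)\ll K^{\varepsilon-j}$ for $r\le K$, and $\mathcal P_k(1)\sim c_g(\log k)^3$.

**(W1)** [WW, Theorem 4.1]. Let $1/3<\alpha\le2/3$, $\rho<\alpha-1/3$, and $0\le h\in C_c^\infty((0,\infty))$. For $L\asymp K^\alpha$ and $r\le K^\rho$,
$$\sum_kh\Big(\frac{k-1-K}L\Big)E(k;r)\ll rK^{1/2+\varepsilon}L^{-1/2}.$$
In particular, as in [LLY],
$$\sum_{k\asymp K,\ |k-x|\le H}M(k)\ll K^\varepsilon(H+K^{1/3}).\tag{2.2}$$

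**(W2)** [WW, §§5.3–5.5 and Proposition 1.3]. Let $0<a<25/174$ and $c(a)=1-(1+a)^{-3}$. There is a mollifier $\mathfrak m_f=\sum_{r\le K^{2a}}x_r\lambda_f(r)r^{-1/2}$, with real $x_r\ll K^\varepsilon$, having the following properties for each fixed integer $t\ge1$.

Expand $\lambda_f(t)\mathfrak m_f$ and $\lambda_f(t)\mathfrak m_f^2$ linearly in the $\lambda_f(r)$. Replace $\lambda_f(r)$ by $\mathcal Q_k(r)$ in the first and by $\mathcal P_k(r)$ in the second. The results are $\mathbf 1_{t=1}+o(1)$ and $\mathbf 1_{t=1}/c(a)+o(1)$, uniformly for $k\asymp K$. Moreover, the mean of $\sum^h_f\lambda_f(t)L_f^2\mathfrak m_f^2$ with weights $h((k-1-K)/K)$ is $\mathbf 1_{t=1}/c(a)+o(1)$.

**(W3)** [WW, Lemma 5.1]. For each $\varepsilon>0$ there is an integer $B$ such that $Q_f=\sum_{n\mid B}\lambda_f(n^2)/n\ge0$ and $\sum^h_f|Q_f-L(1,\mathrm{sym}^2f)/\zeta(2)|^2\le\varepsilon$ for all large $k$.

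## 3. Three lemmas from analysis

Let $I$ be an interval of length $\asymp\delta\le1$. A function $\chi$ is *adapted* to $I$ if it is supported in $I$ and $\chi^{(j)}\ll_j\delta^{-j}$. A distribution $\Psi$ is *weakly* $O(W)$ on $I$ if, for some fixed $N$,
$$\Big|\int\Psi\psi\Big|\ll W\delta\max_{j\le N}\delta^j\|\psi^{(j)}\|_\infty\qquad(\psi\in C_c^\infty(I)).$$
A series $\sum\Psi_\pi$ is *absolutely weakly* $O(W)$ if $\sum_\pi|\int\Psi_\pi\psi|$ satisfies this bound.

For a compactly supported distribution $\Psi$ and a sequence $\mu$, write
$$\langle\Psi\rangle_K^2=\frac1K\int_{|\xi|\asymp K}|\hat\Psi(\xi)|^2d\xi,\qquad\langle\mu\rangle_K^2=\frac1K\sum_{n\asymp K}\mu(n)^2 .$$
These ranges may be enlarged by bounded factors on the right of an inequality. Note that $\langle\Psi(\cdot/\delta)\rangle_K=\delta\langle\Psi\rangle_{\delta K}$.

**Lemma 5.** Let $\Psi$ be compactly supported and weakly $O(W)$ in an interval of length $\asymp1$. Let $\iota$ be a diffeomorphism with $|\iota'|\asymp1$ and bounded derivatives. Then $\langle\Psi\circ\iota\rangle_T\ll\langle\Psi\rangle_T+T^{-A}W$.

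*Proof.* Split $\Psi$ smoothly into the frequencies $T/C\le|\xi|\le CT$ and the rest. Composition with $\iota$ is bounded on $L^2$, which handles the first part. For large $C$ the rest contributes $O(T^{-A}W)$ by non-stationary phase. ∎

**Lemma 6.** Let $\mathcal D=\partial^2-V$, where $V^{(j)}\ll\delta^{-2-j}$ on $I$. Let $\chi$ be adapted to $I$ and let $\delta|\xi|\ge1$.

(i) Suppose $\Psi=\sum\Psi_\pi$ is absolutely weakly $O(W)$, with $\mathcal D\Psi_\pi=\lambda_\pi\Psi_\pi$ and $|\lambda_\pi+\xi^2|\gg\xi^2$. Then $\widehat{\chi\Psi}(\xi)\ll\delta W(\delta|\xi|)^{-A}$.

(ii) If $\Psi$ is weakly $O(W)$, then $\widehat{\chi\Psi}(\xi)=\xi^{-12}\widehat{\chi_1\mathcal D^6\Psi}(\xi)+O(\delta W(\delta|\xi|)^{-A})$, where $\delta|\xi|(\chi_1-\chi)$ is adapted to $I$.

*Proof.* We have $\mathcal D(\chi e^{-i\xi\theta})=-\xi^2e^{-i\xi\theta}(1-\mathcal R)\chi$, where $\mathcal R\chi=\xi^{-2}(\chi''-2i\xi\chi'-V\chi)$. The operator $\delta|\xi|\mathcal R$ preserves adapted functions. For (i), iterate the identity $(\lambda_\pi+\xi^2)\widehat{\chi\Psi_\pi}(\xi)=\xi^2\widehat{(\mathcal R\chi)\Psi_\pi}(\xi)$. For (ii), let $\chi_1$ be a long partial sum of the power series for $(1-\mathcal R)^{-6}\chi$. ∎

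**Lemma 7.** Let $J\subset\mathbb C$ be a segment. Suppose that, for $\zeta$ within $c\delta$ of $J$, the function $V$ is holomorphic and exponentially decaying along $\zeta+[0,\infty)$, with $\int_0^\infty|V(\zeta+s)|ds\ll1/\delta$. Let $\Re\kappa\ge0$ and $|\kappa|\delta\ge1$. Then the solution of $y''=(\kappa^2+V)y$ asymptotic to $e^{-\kappa\zeta}$ is $e^{-\kappa\zeta}(1+b(\zeta))$, where $b^{(j)}\ll(|\kappa|\delta)^{-1}\delta^{-j}$ on $J$.

*Proof.* Iterate the Volterra equation
$$b(\zeta)=\int_0^\infty\frac{1-e^{-2\kappa s}}{2\kappa}V(\zeta+s)(1+b(\zeta+s))\,ds,$$
and apply Cauchy's estimates. ∎

## 4. Fields and their products

Let $G=\mathrm{PSL}_2(\mathbb R)$, $X=\mathrm{PSL}_2(\mathbb Z)\backslash G$ and $X_r=\Gamma_0(r)\backslash G$, the last two with probability measures. We identify $x\in X$ with the lattice $\mathbb Z^2x$. Put $a_r=\mathrm{diag}(r^{1/2},r^{-1/2})$.

A function $\varphi$ on $X$ gives two functions on $X_r$, namely $\varphi$ and $\varphi_r(x)=\varphi(a_rx)$. We have $\int_{X_r}\varphi_r\overline{\varphi'}=\langle A_r\varphi,\varphi'\rangle$. Here $A_r$ averages over the $\nu(r)\ll r^{1+\varepsilon}$ rescaled sublattices with cyclic quotient of order $r$. Its eigenvalue $\omega_f(r)$ on $f$ satisfies
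$$\sqrt r\,\lambda_f(r)=\sum_{d^2\mid r}\nu(r/d^2)\,\omega_f(r/d^2),\qquad\omega_f(r)\ll r^{-1/2+\varepsilon},\tag{4.1}$$
by Deligne's bound. We normalize the Casimir operator $\Omega$ so that its eigenvalue $\lambda_\pi$ is $-\frac14-t^2$ on a principal series and $\frac k2(\frac k2-1)$ on a discrete series.

A *field of dimension* $\Delta$ is a continuous $G$-equivariant map $v\mapsto\varphi(v)$ from the smooth densities $v(u)|du|^{1-\Delta}$ on $\mathbb P^1(\mathbb R)$ to $C^\infty(X_r)$. We write $\varphi(v)=\int\varphi(u)v(u)\,du$ and $\bar\varphi(v)=\overline{\varphi(\bar v)}$. We use two examples.

**The field $\mathbf g$, of dimension $\ell/2$.** For $\Im u>0$ put $\mathbf g(u)(x)=(g|_\ell x)(u)$. This is $O((\Im u)^{-\ell/2})$ uniformly in $x$, so it has a distributional boundary value. Each $\mathbf g(v)$ is bounded and rapidly decreasing.

**The field $\mathbf E=\bar{\mathbf E}$, of dimension $1/2$.** Put $\tilde v(c,d)=|c|^{-1}v(-d/c)$ and
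$$\mathbf E(v)(x)=\frac12\sum_{0\ne\mathbf w\in\mathbb Z^2x}\tilde v(\mathbf w)|\mathbf w|^{1-2s}\Big|_{s=1/2}.$$
The series continues holomorphically to $s=1/2$. Changing the norm changes it by $1-2s$ times a series of the same kind, so $\mathbf E$ is equivariant. If $\mathbf w\in\mathbb Z^2x$ is primitive and $Y=|\mathbf w|^{-2}\gg1$, the Fourier expansion gives
$$\mathbf E(v)(x)=Y^{1/2}\big(c_v(\mathbf w/|\mathbf w|)\log Y+c_v'(\mathbf w/|\mathbf w|)\big)+O(Y^{-A}),\tag{4.2}$$
where $c_v,c_v'$ are smooth. On functions of $\mathbf w$, $\Omega$ acts as $Y\partial_Y(Y\partial_Y-1)$. Hence $\Omega^3$ kills the product of two constant terms at the same cusp.

A *pair* consists of two fields from $\{\mathbf g,\bar{\mathbf g},\mathbf g_r,\bar{\mathbf g}_r\}$ (a cuspidal pair), or of two fields from $\{\mathbf E,\mathbf E_r\}$ (an Eisenstein pair). For a pair $(\varphi_1,\varphi_2)$ put $\Pi=\varphi_1(v_1)\varphi_2(v_2)$. Then $\Omega^3\Pi$ is rapidly decreasing. Put $\mathcal L(T)=1$ in the cuspidal case and $\mathcal L(T)=(\log2T)^6$ in the Eisenstein case.

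A *bump of width* $1/T$ is a function $v_j(u)=Tv_j^0(T(u-u_j))$, where $u_j\ll1$ and $v_j^0$ lies in a bounded subset of $C_c^\infty(\mathbb R)$.

**Lemma 8.** If $v_1,v_2$ are bumps of width $1/T$ whose supports are at distance $\gg1$, then $\|\Omega^3\Pi\|_2^2\ll r^\varepsilon T^{12+4\Delta}\mathcal L(T)$.

*Proof.* Let $\tau_j\in G$ be the map $u\mapsto u_j+u/T$. Then $\varphi_j(v_j)(x)=T^\Delta\varphi_j(v_j^0)(x\tau_j)$ and $\|\tau_2^{-1}\tau_1\|\asymp T$. On $v_1\otimes v_2$, $\Omega$ acts as a second order operator with polynomial coefficients. So $\Omega^3\Pi$ is $T^6$ times a sum of $O(1)$ products like $\Pi$. This settles the cuspidal case.

For Eisenstein pairs it suffices to treat $(\mathbf E_r,\mathbf E)$, since two equal fields reduce to $r=1$. Choose $\mathbf w_1\in\mathbb Z^2a_rx$ and $\mathbf w_2\in\mathbb Z^2x$ non-zero with $|\mathbf w_j\tau_j|$ minimal. Put $Y_j=|\mathbf w_j\tau_j|^{-2}$ and $l_j=\log(2+Y_j)$. We claim that
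$$\Omega^3\Pi(x)\ll T^7(Y_1Y_2)^{1/2}l_1l_2\Big(1+\frac{Y_1Y_2}{rT^2}\Big)^{-A}.\tag{4.3}$$
If $\mathbf w_1,\mathbf w_2$ are not parallel, then $r^{-1/2}\le|\det(\mathbf w_1,\mathbf w_2)|\ll T(Y_1Y_2)^{-1/2}$, and (4.2) suffices. If they are parallel, the ratio of their lengths lies in $[r^{-1/2},r^{1/2}]$, so $\min(Y_1,Y_2)^2\gg Y_1Y_2/(rT^2)$. The constant terms then cancel, and the remainder gains $\min(Y_1,Y_2)^{-A}$. This proves (4.3).

Next we show that
$$\mathrm{vol}\{x:Y_1\asymp Z_1,\ Y_2\asymp Z_2\}\ll\frac1{Z_1Z_2}+\frac{r^\varepsilon(\log2T)^{1/2}}{(rT^2Z_1Z_2)^{1/2}}.\tag{4.4}$$
Majorize each condition by a spherical incomplete Eisenstein series. Its mean is $O(1/Z_j)$, and its component at spectral parameter $t$ is $O(Z_j^{-1/2}(1+|t|)^{-A})$. On that component $A_r$ is $O(r^{-1/2+\varepsilon})$, and the spherical function at $\tau_2^{-1}\tau_1$ is $O(T^{-1}\min(\log2T,1+1/|t|))$. Parseval's formula gives (4.4).

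The lemma follows from (4.3) and (4.4) by summing over dyadic $Z_1,Z_2$. ∎

Decompose $L^2(X_r)$ into irreducible representations $\pi$, consisting of Hecke eigenfunctions when $r=1$. Sums over $\pi$ include the integral over the continuous spectrum. Realize a principal series with parameter $t\ge1$ unitarily in $L^2(\mathbb R,dy)$, as densities of weight $s=\frac12+it$. Write $u_{ij}=u_i-u_j$.

**Lemma 9.** For such $\pi$ there is $\beta_\pi=(\beta_\pi^+,\beta_\pi^-)\in\mathbb C^2$ such that, when $v_1,v_2$ have disjoint supports, the $\pi$-component of $\Omega^3\Pi$ is
$$\lambda_\pi^3\iint\beta_\pi^\pm\,|u_{12}|^{-2\Delta}\Big(\frac{|u_{12}|}{|y-u_1||y-u_2|}\Big)^{s}v_1(u_1)v_2(u_2)\,du_1du_2 .\tag{4.5}$$
The sign is $+$ when $y$ lies on the positively oriented arc from $u_1$ to $u_2$. Moreover,
$$m(n):=n^{1-4\Delta}\sum_{n\le t<n+1}|\beta_\pi|^2\quad\text{satisfies}\quad\sum_{n\asymp T}m(n)\ll r^\varepsilon T\mathcal L(T).\tag{4.6}$$

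*Proof.* The kernel is an invariant distribution in $(u_1,u_2,y)$. On the two open orbits it must have the form (4.5), which is locally integrable for $u_1\ne u_2$. There is no further term supported on $y=u_1$ or $y=u_2$. Indeed, the torus fixing $u_1,u_2$ forces homogeneity of degree $-s$ there, whereas derivatives of the delta function have integer degree.

Take non-negative bumps of mass one, and let $t\le cT$ with $c$ small. For $y$ in a fixed interval inside either arc, the phase in (4.5) is almost constant. Hence
$$\|(\Omega^3\Pi)_\pi\|\gg t^6|\beta_\pi|.\tag{4.7}$$
Now (4.6) follows from Lemma 8. ∎

For two pairs with dimensions $\Delta,\Delta'$ and coefficients $\beta,\beta'$, put
$$\mu(n)=n^{1-2\Delta-2\Delta'}\sum_{n\le t<n+1}|\beta_\pi||\beta'_\pi|\le\sqrt{m(n)m'(n)}.$$

## 5. Decorrelation

**Proposition 10.** For $r=1$ and the pairs $(\mathbf g,\bar{\mathbf g})$ and $(\mathbf E,\mathbf E)$, we have $\sum_{n\asymp T}\mu(n)=o(T(\log T)^3)$.

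*Proof.* Let $\Pi^g,\Pi^E$ be the two products, formed with a fixed $v_1^0=v_2^0\ge0$ of mass one. Let $\mathcal H_p=(1+1/p)A_p$, which is $1/p$ times the sum over the sublattices of index $p$. Fix a large $P$ and put
$$\mathcal M=\prod_{p\le P}(1-\mathcal H_p/12).$$
Since $\|\mathcal H_p\|\le3/2$, $\mathcal M$ acts on each $\pi$ by a positive scalar. By (4.7) and Cauchy–Schwarz,
$$\sum_{cT/2\le t\le cT}|\beta_\pi||\beta'_\pi|\ll T^{-6}\,\|\mathcal M^{-1}\Pi^g\|\,\|\mathcal M\Omega^3\Pi^E\|.\tag{5.1}$$

*The cuspidal factor.* Put $\varphi=\mathbf g(v_1^0)$ and $\Phi=\varphi_n\bar\varphi$, a bounded function on $X_n$. For fixed $n$, the Howe–Moore theorem gives
$$T^{-2\ell}\langle A_n\Pi^g,\Pi^g\rangle=\int_{X_n}\Phi(x\tau_1)\overline{\Phi(x\tau_2)}\,dx\longrightarrow\omega_g(n)^2\|\varphi\|_2^4 .$$
The function $\omega_g$ is multiplicative, with $\omega_g(p)=\lambda_g(p)\sqrt p/(p+1)$ and $\omega_g(p^2)\ll1/p$. Also $\mathcal H_p^2=(1+1/p)A_{p^2}+(p+1)/p^2$. Since $(1-x)^{-2}\le1+2x+4x^2$ for $|x|\le1/8$, we obtain
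$$\limsup_{T\to\infty}T^{-2\ell}\|\mathcal M^{-1}\Pi^g\|^2\ll\prod_{p\le P}\Big(1+\frac{\lambda_g(p)^2}{6p}+\frac1{36p}+O(p^{-2})\Big)\ll(\log P)^{7/36}.$$
The last step uses $\sum_{p\le P}\lambda_g(p)^2/p=\log\log P+O(1)$.

*The Eisenstein factor.* We use the notation of Lemma 8. Exactly one sublattice of index $p$ contains $\mathbf w_j$. Passing to it multiplies the height $Y_j$ in that direction by $p$. Passing to any other divides it by $p$. By (4.2), the corresponding Eisenstein factor is multiplied by $p^{\pm1/2}$, up to an error $O_p(Y_j^{1/2})$.

Up to these errors, $\mathcal H_p$ therefore multiplies the product by $1+1/p$ if one sublattice contains both vectors, and by $3/p-1/p^2$ otherwise. Both numbers are at least $3/p-1/p^2$. Distinct primes act independently, and the multipliers do not depend on the $v_j^0$. Hence
$$\mathcal M\Omega^3\Pi^E(x)\ll T^7(Y_1Y_2)^{1/2}\big((\log P)^{-1/4}l_1l_2+O_P(l_1+l_2)\big).$$
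We use this where $Y_1Y_2\le T^2$. Elsewhere we use (4.3), which holds for $\mathcal M\Omega^3\Pi^E$ with a constant depending on $P$. By (4.4),
$$T^{-14}\|\mathcal M\Omega^3\Pi^E\|^2\ll(\log P)^{-1/2}(\log T)^6+O_P\big((\log T)^{11/2}\big).$$

Since $7/36<1/2$ and $P$ is arbitrary, (5.1) is $o(T^{\ell+1}(\log T)^3)$. ∎

## 6. Four-point functions

Let $(\varphi_1,\varphi_2)$ and $(\varphi_3,\varphi_4)$ be pairs of dimensions $\Delta$ and $\Delta'$. We call the quadruple *mixed* if one pair is cuspidal and the other Eisenstein. Put
$$\Lambda(v_1,\dots,v_4)=\int_{X_r}\prod_j\varphi_j(v_j).$$
For four Eisenstein fields the integral is regularized in Zagier's way (see [MV, §4.3]). The integral up to height $Y$ equals $Y\cdot\mathrm{polynomial}(\log Y)+\Lambda+o(1)$, and this defines $\Lambda$. Translating the cutoff changes only the polynomial. So $\Lambda$ is $G$-invariant and is symmetric in the four factors.

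The set of cyclically ordered quadruples $(u_1,u_2,u_3,u_4)$ is $G\times(0,1)$, with invariant $z=u_{12}u_{34}/(u_{13}u_{24})$. On this set $\Lambda$ has kernel $|u_{12}|^{-2\Delta}|u_{34}|^{-2\Delta'}F(z)$, for a generalized function $F$. Put
$$z=\cosh^{-2}(\theta/2),\qquad\Psi(\theta)=(\sinh\theta)^{1/2}F,\qquad\sigma=2\Delta+2\Delta'-\tfrac32 .$$
The Casimir operator in the first two variables acts on $F$ as $-u_{12}^2\partial_1\partial_2=\partial_\theta^2+\coth\theta\,\partial_\theta$. On $\Psi$ it acts as
$$\mathcal D=\partial_\theta^2+\frac1{4\sinh^2\theta}-\frac14 .$$

Let $\beta$ and $\beta'$ be the coefficients of $(\varphi_1,\varphi_2)$ and $(\bar\varphi_4,\bar\varphi_3)$. Parseval's formula for $\int\Omega^3(\varphi_1\varphi_2)\,\Omega^3(\varphi_3\varphi_4)$ gives
$$\mathcal D^6\Psi=\sum_\pi\Psi_\pi,\qquad\mathcal D\Psi_\pi=\lambda_\pi\Psi_\pi .\tag{6.1}$$

For an unmixed quadruple, let $F^*$ and $\Psi^*$ belong to $(\varphi_2,\varphi_3,\varphi_4,\varphi_1)$. Symmetry gives $F(z)=(z/(1-z))^{2\Delta}F^*(1-z)$. Equivalently,
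$$\Psi(\theta)=\sinh(\theta/2)^{-\sigma}\Psi^*(\theta^*),\qquad\sinh\frac\theta2\,\sinh\frac{\theta^*}2=1 .\tag{6.2}$$

Call an interval with midpoint $\theta_0>0$ *standard* if its length is $\asymp\delta:=\min(1,\theta_0)$ and its distance from $0$ is $\gg\delta$. For $\theta_0\le1$, the map $\theta\mapsto\theta^*$ takes it to a standard interval near $2\log(1/\delta)+O(1)$. In the variable $\theta/\delta$ this map satisfies the hypotheses of Lemma 5.

**Lemma 11.** On a standard interval, $\Psi$ is weakly $O(W)$ and the series (6.1) is absolutely weakly $O(\delta^{-12}W)$. Here
$$W=r^C\delta^{-\sigma-1}e^{\theta_0/2}\mathcal L(e^{\theta_0}/\delta)\ \text{ (unmixed)},\qquad W=(re^{\theta_0}/\delta)^C\ \text{ (mixed)}.$$

*Proof.* By a partition of unity we may assume that the interval has length $c\delta$, with $c$ small. With $q=e^{-\theta_0}$, the quadruple $(-q,q,1,-1)$ has $\theta=\theta_0$. Let $b_1,b_2,b_4$ be smooth functions of mass one, concentrated at $-q,q,-1$ on the scales $c\delta q,c\delta q,c\delta$. For a test function $\psi$ put
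$$v=|u_{12}|^{2\Delta}|u_{34}|^{2\Delta'}b_1(u_1)b_2(u_2)b_4(u_4)\,\psi(\theta)\,|\partial\theta/\partial u_3| .$$
Then $\Lambda(v)=\int F\psi\,d\theta$.

Apply the dilation $u\mapsto u/q$ to the first two variables. This changes no norm of $\varphi_1\varphi_2$. After it, Fourier series express $v/\delta$ as an absolutely convergent combination of products of four bumps of width $\asymp\delta$. Lemma 8 and Cauchy–Schwarz now give the claim about (6.1).

In the cuspidal case the same argument bounds $\Psi$. In the mixed case $\Lambda$ converges absolutely and is bounded by fixed Sobolev norms of $v$, which suffices.

In the Eisenstein case, $F$ is weakly $O(r^C)$ on $[1,3]$. This is because all four factors are $O(r^C)$ below height $r^2$, and are given by (4.2) at a common cusp above it. We have just shown that $\Omega^6F$ is weakly $O(r^\varepsilon)$ on standard intervals in $[1,\infty)$.

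Now $\Omega=(\sinh\theta)^{-1}\partial_\theta\sinh\theta\,\partial_\theta$. So if $\Omega F_1$ is weakly $O(r^C\theta_0^j)$ on these intervals, and $F_1$ is weakly $O(r^C)$ on $[1,3]$, then two integrations show that $F_1$ is weakly $O(r^C\theta_0^{j+1})$. Six such steps show that $F$ is weakly $O(r^C\theta_0^6)$ for $\theta_0\ge1$. The case $\theta_0\le1$ follows from (6.2). ∎

**Proposition 12.** Let $\chi$ be adapted to a standard interval, and let $\delta K$ exceed a large constant. For $\pm\xi\asymp K$,
$$\widehat{\chi\Psi}(\xi)=\sqrt{2\pi}\,e^{\pm i\pi/4}\sum_{t\asymp K}t^{-1/2}\beta_\pi^\pm\overline{\beta_\pi'^\pm}\,\hat\chi(\xi\mp t)+R(\xi).\tag{6.3}$$
The sum is over any fixed range $t\asymp K$ containing all the intervals $[|\xi|/2,2|\xi|]$. The root mean square of $R$ over $|\xi|\asymp K$ is
$$\ll K^{\sigma-1}(\delta K)^{-1/2}\sum_{n\asymp K}\mu(n)+\delta W(\delta K)^{-A}.\tag{6.4}$$
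Consequently
$$\langle\chi\Psi\rangle_K\ll K^\sigma\langle\mu\rangle_K+\delta W(\delta K)^{-A}.\tag{6.5}$$
If $\chi$ is a sum of such functions over distinct dyadic $\theta_0\ll1$, then (6.5) holds with only its last term summed over $\theta_0$.

*Proof.* For a principal series with $t\ge1$, we compute $\Psi_\pi$ by integrating the product of two kernels (4.5) over $y$. There are four arcs. Take $(u_1,u_2,u_3,u_4)=(-1,z-1,0,\infty)$.

On $(u_3,u_4)$, the substitution $y=\sqrt{1-z}\,e^x$ gives Heine's integral for the Legendre function:
$$\int_{\mathbb R}(\cosh\theta+\sinh\theta\cosh x)^{-s}dx=2Q_{s-1}(\cosh\theta).$$
On $(u_2,u_3)$, Euler's integral gives
$$\frac\pi{\sin\pi s}\,z^s\,{}_2F_1(s,s;1;1-z)=\frac{\pi}{\cosh\pi t}P_{-s}(\cosh\theta).$$
The other two arcs follow by symmetry. Thus
$$\Psi_\pi=2\lambda_\pi^6\sqrt{\sinh\theta}\,\Big(\beta^+\overline{\beta'^+}Q_{-s}+\beta^-\overline{\beta'^-}Q_{s-1}+\frac{\pi\beta^-\overline{\beta'^+}}{\cosh\pi t}P_{-s}\Big).$$

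The function $P_{-s}$ is a bounded combination of the two $Q$'s. Also $\sqrt{\sinh\theta}\,Q_{\kappa-1/2}(\cosh\theta)$ is $\sqrt{\pi/2}\,\Gamma(\kappa+\frac12)/\Gamma(\kappa+1)$ times the solution in Lemma 7, with $V=-1/(4\sinh^2\theta)$. Taking $\kappa=\mp it$, we obtain for $t\asymp K$
$$\Psi_\pi=\lambda_\pi^6\sqrt{2\pi/t}\,\sum_\pm e^{\pm i\pi/4}e^{\pm it\theta}\big(\beta^\pm\overline{\beta'^\pm}+b_\pm(\theta)\big),\qquad b_\pm^{(j)}\ll\frac{|\beta||\beta'|}{\delta K}\,\delta^{-j}.$$

Apply Lemma 6(ii), and remove all other $\pi$ by Lemma 6(i). Since $\lambda_\pi^6\xi^{-12}=1+O((1+||\xi|-t|)/K)$, we get (6.3) with
$$R(\xi)\ll K^{\sigma-1}\sum_{n\asymp K}\frac{\mu(n)}{(1+\delta||\xi|-n|)^2}+\delta W(\delta K)^{-A}.$$
Minkowski's inequality gives (6.4).

Finally, on any interval $J$ of bounded length we have Gallagher's inequality
$$\int_J\Big|\sum c_\pi e^{it\theta}\Big|^2d\theta\ll\sum_n\Big(\sum_{n\le t<n+1}|c_\pi|\Big)^2 .$$
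By Plancherel, the main term of (6.3) therefore has root mean square $O(K^\sigma\langle\mu\rangle_K)$ for every bounded $\chi$ supported in $J$. The first term of (6.4) sums geometrically over dyadic $\delta$. This proves the remaining assertions. ∎

## 7. The self-improving inequality

**Proposition 13.** Every pair satisfies $\langle m\rangle_K\ll r^\varepsilon\mathcal L(K)$. For a cuspidal pair with $r=1$, and $K$ large in terms of $V\ge1$,
$$\sum_{K\le n\le2K,\ m(n)>V}m(n)^2\ll KV^{-1/3}.\tag{7.1}$$

*Proof.* Let $N(K)$ be the supremum of $(T^{-1}\sum_{T\le n\le2T}m(n)^2)^{1/2}$ over $1\le T\le K$ and over all pairs of the given type. It is finite.

Given a pair, use the quadruple $(\varphi_1,\varphi_2,\bar\varphi_2,\bar\varphi_1)$. Then $\beta'=\beta$, so the coefficients in (6.3) are non-negative. Let $L$ and $B$ be parameters exceeding a large constant, with $K\ge10L$. Implied constants below do not depend on $L$ or $B$.

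Let $\chi_\delta$ be adapted to a standard interval with $\theta_0\asymp\delta$, where $B/K\le\delta\ll1/L$. Apply (6.2), Lemma 5, and then (6.5) to $\Psi^*$ at frequency $\delta K$. Both pairs of the rotated quadruple have the given type. So
$$\langle\chi_\delta\Psi\rangle_K\ll\delta^{1-\sigma}\Big((\delta K)^\sigma N(K)+\frac{r^C\mathcal L(K)}{\delta(\delta K)^{A}}\Big)\ll K^\sigma\Big(\delta N(K)+\frac{r^C\mathcal L(K)}{(\delta K)^{A}}\Big).\tag{7.2}$$
The factor $\delta$ in front of $N(K)$ is the source of the gain.

Fix a real even $b\in C_c^\infty((-1,1))$ with $\hat b\ge0$, and $\hat b\ge1$ on $[-2,2]$. Put $m_L(\xi)=\sum_{|n-\xi|\le L}m(n)$. For $K/2\le\xi\le3K$, positivity gives
$$K^\sigma m_L(\xi)\ll\sum_\pm\sum_{K/4\le t\le6K}t^{-1/2}|\beta_\pi^\pm|^2\,\hat b\Big(\frac{\xi-t}L\Big).$$
Write $b(L\theta)=\chi_0(\theta)+\sum_\delta(\chi_\delta(\theta)+\chi_\delta(-\theta))$. Here $\chi_0$ is bounded and supported in $|\theta|\ll B/K$, and the $\chi_\delta$ are real and as above, with $\delta$ dyadic.

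We bound the contribution of $\chi_0$ trivially by (4.6). To each $\chi_\delta$ we apply (6.3), (6.4), (4.6) and (7.2). Summing over $\delta$ gives
$$m_L(\xi)\le C_1LBr^\varepsilon\mathcal L(K)+Z(\xi),\tag{7.3}$$
where $Z\ge0$ has root mean square
$$\ll L\big(r^\varepsilon B^{-1/2}+r^CB^{-A}\big)\mathcal L(K)+N(K).\tag{7.4}$$

Take $B\asymp r^\varepsilon$ and $A>C/\varepsilon$. Since $m_L(\xi)^2\ge\sum_{|n-\xi|\le L}m(n)^2$,
$$\Big(\frac1K\sum_{K\le n\le2K}m(n)^2\Big)^{1/2}\ll\Big(\frac1{KL}\int_{K/2}^{3K}m_L^2\Big)^{1/2}\ll L^{1/2}r^{2\varepsilon}\mathcal L(K)+L^{-1/2}N(K).$$
For $K<10L$ the same final bound follows from (4.6). The right side increases with $K$, so it also bounds $N(K)$. Taking $L$ to be a large constant, we absorb the last term. This proves the first claim.

For (7.1) take $r=1$ and $B=L^2$. Then $Z$ has root mean square $O(1)$, by (7.4) and the first claim. If $m(n)>2C_1L^3$, then (7.3) gives $m_L(\xi)\le2Z(\xi)$ for $|\xi-n|\le L$. The sum of $m(n)^2$ over such $n$ is therefore $\ll L^{-1}\int Z^2\ll K/L$. Take $L\asymp V^{1/3}$. ∎

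From now on the quadruple is $(\mathbf g_r,\bar{\mathbf g},\mathbf E_r,\mathbf E)$, so that $\sigma=\ell-\frac12$.

**Corollary 14.** We have $\langle\mu\rangle_T\ll r^\varepsilon(\log2T)^3$. If $r=1$, then $\langle\mu\rangle_T=o((\log T)^3)$.

*Proof.* Let $m$ belong to the cuspidal pair and $m'$ to the Eisenstein pair. The first claim follows from $\mu^2\le mm'$, Cauchy–Schwarz and Proposition 13.

For $r=1$, put $\mathcal L=(\log T)^6$ and split $\sum_{n\asymp T}\mu(n)^2$ into three parts.

- The terms with $m>V$ contribute $O(V^{-1/6}T\mathcal L)$, by (7.1) and Cauchy–Schwarz.
- The terms with $m\le V$ and $m'>V^2\mathcal L$ contribute at most $(V\mathcal L)^{-1}\sum m'^2\ll T\mathcal L/V$.
- The remaining terms have $\mu\le V^{3/2}\mathcal L^{1/2}$. For fixed $V$ they contribute $o(T\mathcal L)$, by Proposition 10.

Let $T\to\infty$ and then $V\to\infty$. ∎

## 8. The holomorphic expansion

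We now pair the first field with the third:
$$\Lambda=\big\langle A_r(\mathbf g(v_1)\mathbf E(v_3)),\ \mathbf g(\bar v_2)\mathbf E(\bar v_4)\big\rangle_{L^2(X)} .$$
Put $z=\sin^2(\vartheta/2)$ with $0<\vartheta<\pi$, and
$$U(\vartheta)=\sin(\vartheta/2)^{-\sigma}\Psi(\theta)=\sqrt2\,z^{-\ell/2-1/4}(1-z)^{1/4}F(z),\qquad\sinh\frac\theta2=\cot\frac\vartheta2 .\tag{8.1}$$
Parseval's formula on $X$ gives $U=\sum_\pi U_\pi$. Consider an interval of length $\asymp\delta$ at distance $\asymp\delta$ from $\{0,\pi\}$. There this series is absolutely weakly $O(\delta^{-C})$, by the argument of Lemma 11.

Put $\kappa=(k-1)/2$, $M^*(k)=\sum^h_f\omega_f(r)L_f^2$ and $S_r^*(\vartheta)=\sum_kw(k/K)M^*(k)e^{-i\kappa\vartheta}$.

**Proposition 15.** Fix $\eta>0$ and let $r\le K$. Let $\chi$ be a sum of $O(\log K)$ functions adapted to such intervals, each of length $\gg\delta\ge K^{-1+\eta}$. Then
$$\int|\chi S_r^*|^2\ll K^{1-2\sigma}\langle\chi U\rangle_K^2+r^{-1}K^{\varepsilon-1}(\delta^{-1}+K^{1/3})^2 .$$

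*Proof.* We first compute the term $U_f$ belonging to $f\in H_k$. Define $\mathbf f(u)$ in the same way as $\mathbf g(u)$. These vectors span the holomorphic representation generated by $f$, and
$$\langle\mathbf f(u'),\mathbf f(u)\rangle=2^kN_f\,(-i(u'-\bar u))^{-k},\qquad N_f\propto\Gamma(k)(4\pi)^{-k}L(1,\mathrm{sym}^2f).$$
Here $\propto$ hides a non-zero constant independent of $f$, $k$ and $r$.

Let $\Im u_1,\Im u>0$. Unfolding the Eisenstein series shows that $\langle\mathbf g(u_1)\mathbf E(u_3),\mathbf f(u)\rangle$ is a smooth density in $u_3$. Its value at $u_3=\infty$ is a constant times the value at $s=1/2$ of
$$\zeta(2s)\int_0^\infty\!\!\int_0^1g(x+yu_1)\overline{f(x+yu)}\,y^{(k+\ell)/2+s}\frac{dx\,dy}{y^2}.$$
Inserting the Fourier expansions and using equivariance, we get
$$\langle\mathbf g(u_1)\mathbf E(u_3),\mathbf f(u)\rangle=c_f\,(-i(u_1-\bar u))^{-k_+}(u_1-u_3)^{k_--1}(\bar u-u_3)^{-k_-},\tag{8.2}$$
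with principal branches and $c_f\propto L_f\,\Gamma(k_+)(2\pi)^{-k_+}$. The same unfolding shows that antiholomorphic representations contribute nothing.

By (8.2) and the beta integral, the projection of $\mathbf g(u_1)\mathbf E(\infty)$ to the representation of $f$ is
$$\frac{c_f}{2^kN_f\,\mathrm B(k_-,k_+)}\int_0^\infty y^{k_--1}\,\mathbf f(u_1+iy)\,dy .$$
Pair this with $\mathbf g(\bar u_2)\mathbf E(0)$ using (8.2), and let $(u_1,u_2)\to(1-z,1)$. At this configuration the kernel of $\Lambda$ is $z^{-\ell}F(z)$. The contribution of $f$ to it is $\omega_f(r)$ times
$$\frac{c_f^2\,i^{-k_-}}{2^kN_f\,\mathrm B(k_-,k_+)}\int_0^\infty\frac{y^{k_--1}\,dy}{(y+iz)^{k_+}(y-i(1-z))^{k_-}}=\frac{c_f^2}{(2i)^kN_f}\,z^{-k_+}\,{}_2F_1(k_-,k_+;k;1/z),$$
where $\arg(1-1/z)=-\pi$. Hence $U_f(\vartheta)\propto\omega_f(r)c_f^2N_f^{-1}\mathcal J_\kappa(i\vartheta)$, where
$$\mathcal J_\kappa(\zeta)=\Big(2\sinh\frac\zeta2\Big)^{1/2-k}\Big(2\cosh\frac\zeta2\Big)^{1/2}{}_2F_1\Big(k_-,k_+;k;-\sinh^{-2}\frac\zeta2\Big).$$

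This is a normalized Jacobi function of the second kind, with parameters $(\ell-1,0)$; see [Ko]. It is the solution asymptotic to $e^{-\kappa\zeta}$ of
$$y''=(\kappa^2+V_1)y,\qquad V_1(\zeta)=\frac{(\ell-1)^2-1/4}{4\sinh^2(\zeta/2)}+\frac1{16\cosh^2(\zeta/2)} .$$
Correspondingly, the Casimir operator in $(u_1,u_3)$ acts on $U$ as $-\partial_\vartheta^2-V_1(i\vartheta)-\frac14$. Since $c_f^2/N_f\propto2^k\Gamma(k_+)^2\Gamma(k)^{-1}L_f^2/L(1,\mathrm{sym}^2f)$, Stirling's formula gives
$$\sum_{f\in H_k}U_f(\vartheta)\propto\kappa^\sigma(1+O(1/k))\,M^*(k)\,\mathcal J_\kappa(i\vartheta).$$

Let $\xi\asymp K$. By Lemma 6(i), only holomorphic forms with $k\asymp K$ contribute to $\widehat{\chi U}(-\xi)$, up to $O(K^{-A})$. Apply Lemma 7 to $\mathcal J_\kappa$, and replace $\kappa^\sigma$ by $\xi^\sigma$ and $w(k/K)$ by $w(2\xi/K)$. For a piece of $\chi$ of length $\delta'$, this shows that $\widehat{\chi S_r^*}(-\xi)$ is a constant times $w(2\xi/K)\xi^{-\sigma}\widehat{\chi U}(-\xi)$, up to
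$$\ll\frac1K\sum_{k\asymp K}\frac{|M^*(k)|}{(1+\delta'|\kappa-\xi|)^2}+K^{-A}\ll r^{-1/2}K^{\varepsilon-1}(\delta^{-1}+K^{1/3}).$$
The last step uses (4.1) and (2.2). For all other $\xi$ the transform of $\chi S_r^*$ is negligible. Plancherel's formula finishes the proof. ∎

## 9. Proof of Theorem 4

The endpoint $\vartheta=\pi$ needs a separate classical estimate.

**Lemma 16.** For small fixed $\eta>0$ and $|\vartheta-\pi|\ll K^{-1+\eta}$, we have $S_1(\vartheta)\ll K^{1/2+C\eta}$.

*Proof.* Here $w(k/K)e^{-ik\vartheta/2}=i^{-k}w_1(k)$, with $w_1^{(j)}\ll K^{(\eta-1)j}$. Insert the approximate functional equation twice, with variables $m,n\le K^{2+\varepsilon}$, and apply Petersson's formula. The diagonal and $\mathcal P_k(1)$ are smooth in $k$, so their sums against $i^{-k}$ are negligible.

In the off-diagonal, $i^{-k}$ cancels the factor $i^k$. Put $G_0(k-1)=w_1(k)V_k(m)V_k(n)$ and $x=4\pi\sqrt{mn}/c$. Poisson summation gives
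$$\sum_kG_0(k-1)J_{k-1}(x)=\frac i{2\pi}\int\hat G_0(t)\sin(x\sin t)\,dt .$$
Effectively $|t|\le K^{-1+2\eta}$, and $x\ll K^{2+\varepsilon}$, so we may expand $e^{\pm ix(\sin t-t)}$ in a Taylor series. Up to a negligible error, the sum is a combination of terms $x^iG_0^{(j)}(x)$ with $j\ge3i$.

On a dyadic block $m\asymp N_1$, $n\asymp N_2$, we therefore have $c\asymp\sqrt{N_1N_2}/K\ll K^{1+\varepsilon}$. The weight is smooth in $m$ and $n$, and each normalized derivative costs $O(K^{\eta})$.

Open $S(m,n;c)$ and apply Voronoi summation in both variables. This gives $N_1N_2c^{-2}$ times a sum of $\lambda_g(m')\lambda_g(n')S(m',n';c)$, with weights
$$\ll K^{C\eta}(N_1m'/c^2)^{-1-\varepsilon}(N_2n'/c^2)^{-1-\varepsilon}.$$
By Weil's bound the total is $O(K^{C\eta}c^{5/2})$. Dividing by $c\sqrt{N_1N_2}\asymp c^2K$ and summing over $c$ proves the lemma. ∎

*Proof of Theorem 4.* Fix a small $\eta>0$ with $3\eta<1/3-\rho$. Put $\delta_0=K^{-2/3+\eta}$ and $\delta_1=K^{-1+\eta}$. Since $|S_r|$ is even, we consider $0\le\vartheta\le\pi$ and cover it by four ranges. Note that $\delta^2K\ge K^{1/3}$.

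*Range 1: $\vartheta\le2\delta_0$.* Take $h\neq0$ as in (W1), and $L_0=c/\delta_0$ with $c$ small. By Plancherel, the integral over this range is
$$\ll L_0^{-2}\int\Big|\sum_kh\Big(\frac{k-1-x}{L_0}\Big)w(k/K)E(k;r)\Big|^2dx .$$
Replace $w(k/K)$ by $w(x/K)$, bounding the change by (2.2), and apply (W1). We obtain
$$\ll K^{1+\varepsilon}\big(r^2KL_0^{-3}+L_0^2K^{-2}\big)\ll K^\varepsilon\big(r^2K^{3\eta}+K^{1/3-2\eta}\big).$$
This saves a power of $K$ over $\delta^2rK$.

For $\vartheta\ge\delta_0$, the smooth term $\mathcal P_k(r)$ contributes negligibly to $S_r$. So (4.1) gives
$$|S_r|\le r^{-1/2}\sum_{d^2\mid r}\nu(r/d^2)\,|S^*_{r/d^2}|+O(K^{-A}).\tag{9.1}$$

*Range 2: $\vartheta\asymp\delta'$, with $\delta'$ dyadic and $\delta_0\le\delta'\ll\min(1,\delta)$.* Let $\chi$ be adapted to this range. By (8.1), Lemma 5 and (6.5), exactly as in (7.2),
$$\langle\chi U\rangle_K\ll K^\sigma\delta'\langle\mu\rangle_{\delta'K}+K^{-A}.$$
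Proposition 15, Corollary 14 and (9.1) now give
$$\int|\chi S_r|^2\ll\delta'^2r^{1+\varepsilon}K(\log K)^6+K^{1/3-2\eta+\varepsilon}.$$
For $r=1$ the first term is $o(\delta'^2K(\log K)^6)$, uniformly in $\delta'$, because $\delta'K\ge K^{1/3}$. The sum over $\delta'$ is acceptable.

The last two ranges occur only when $\delta\gg1$.

*Range 3: $1\le\vartheta\le\pi-\delta_1$.* The map $\vartheta\mapsto\theta$ is a smooth diffeomorphism up to and past $\vartheta=\pi$. Take one cutoff $\chi$ for the whole range. Lemma 5 and the last assertion of Proposition 12 give $\langle\chi U\rangle_K\ll K^\sigma\langle\mu\rangle_K+K^{-A}$. We conclude as in Range 2, now with error term $K^{1-2\eta+\varepsilon}$.

*Range 4: $\pi-\delta_1\le\vartheta\le\pi$.* The trivial bound $S_r\ll K^{1+\varepsilon}$ gives $O(K^{1+\eta+\varepsilon})$. This suffices for the first assertion, since $\eta$ is arbitrary. For $r=1$, Lemma 16 gives $O(K^{C\eta})$, which suffices for the second. ∎

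## 10. Proofs of Theorems 1–3

Take $w=1$ on $[1/2,3]$. Theorem 1 follows from Theorem 4 with $\delta=\pi$, by Parseval's identity and dyadic summation.

For fixed $h\in C_c^\infty(\mathbb R)$ and $1\le L\le K^{1/3}$, put
$$Z_r(x)=\sum_kh\Big(\frac{k-x}L\Big)w(k/K)E(k;r).$$
Then $|\hat Z_r(\vartheta/2)|\ll L(1+L|\vartheta|)^{-A}|S_r(\vartheta)|$, and $S_r$ has period $2\pi$. Applying Theorem 4 for dyadic $\delta\ge1/L$ gives
$$\int|Z_r(x)|^2dx\ll rK^{1+\varepsilon}.\tag{10.1}$$

*Proof of Theorem 3.* By Fourier inversion, Cauchy–Schwarz and Theorem 4, we have $Z_1(x)=o(K^{1/2}L^{-1/2}(\log K)^3)$ uniformly in $x$. At $L=K^{1/3}$ this proves (a).

For (b), consider the weights $k\in[K,2K]$ with $M(k)\asymp V$. By (2.2), $V\ll K^{1/3+\varepsilon}$. If $V\ge K^{2\varepsilon}$, take $L=VK^{-2\varepsilon}$ and $h\ge\mathbf 1_{[-1,1]}$. Within distance $L$ of such a weight we have $Z_1(x)\gg\sum_{|k-x|\le L}M(k)$.

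By (10.1), these weights therefore satisfy $\sum M(k)^2\ll K^{1+3\varepsilon}/V$. Summing over dyadic $V$ gives $\sum_{k\le K}M(k)^3\ll K^{1+\varepsilon}$. Finally, $\sum_{f\in H_k}L_f^6\ll k^{3+\varepsilon}M(k)^3$. ∎

For non-vanishing we need the first moment in a single weight.

**Lemma 17.** For $r\le k^{1/2}$, we have $\sum^h_fL_f\lambda_f(r)=\mathcal Q_k(r)+O(r^{1/2}k^{-1/2+\varepsilon})$.

*Proof.* The diagonal in Petersson's formula gives $\mathcal Q_k(r)+O(k^{-A})$. In the off-diagonal, take a smooth block $m\asymp N\le k^{2+\varepsilon}$ and put $Y=\sqrt{Nr}/c$. The block is negligible unless $Y\gg k$. So we may assume $c\ll k$ and $k\ll Y\ll k^{5/4+\varepsilon}$.

Voronoi summation in $m$ turns the Kloosterman sum into a Ramanujan sum. The block is then
$$\ll r^{-1/2}\sum_c\frac1c\sum_n|\lambda_g(n)|\,(c,r-n)\,|I(\sqrt{n/r})|,\qquad I(q)=\int b(y/Y)J_{k-1}(y)J_{\ell-1}(qy)\,dy,$$
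where $b$ is smooth, supported in a fixed compact subset of $(0,\infty)$, and has derivatives $O(k^\varepsilon)$.

Since $qY\gg1$, we may use the large-argument form of $J_{\ell-1}$. Together with Bessel's integral for $J_{k-1}$, it gives
$$I(q)=(qY)^{-1/2}\sum_\pm\int_{-\pi}^\pi Y\,\hat b_\pm\big(Y(\sin t\pm q)\big)\,e^{i(k-1)t}dt,$$
with $b_\pm$ of the same kind as $b$. There are three cases.

- If $n>r$, then $Y(q-1)\gg k^{1/2}$, and the total contribution is negligible.
- If $n=r$, each $t$-derivative of the first factor costs $O(Y^{1/2})=O(k^{2/3})$. So $I$ is negligible, by integration by parts.
- If $n<r$, then $I(q)\ll k^{-1/2+\varepsilon}(q(1-q))^{-1/2}$.

Summing over $c$ and $n<r$ gives the result. ∎

*Proof of Theorem 2.* Fix a small $\varepsilon_0>0$. Take $\mathfrak m_f$ as in (W2) and $Q_f$ as in (W3), and put
$$\mathcal W(k)=\sum\nolimits^h_fQ_fL_f^2\mathfrak m_f^2 .$$
By Lemma 17 and (W2), $\sum^h_fQ_fL_f\mathfrak m_f=1+o(1)$ for every $k\asymp K$, since the errors sum to $O(K^{2a-1/2+\varepsilon})$.

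We have $\#H_k\sim(k-1)/12$. So (W3) lets us arrange that $\sum^h_fQ_f\mathbf 1_{L_f\ne0}\le p(k)+\varepsilon_0$. For large $K$, Cauchy–Schwarz then gives
$$(p(k)+\varepsilon_0)\,\mathcal W(k)\ge1-\varepsilon_0\qquad\text{for every }k\asymp K.\tag{10.2}$$

(a) Choose $a<\alpha/4$ with $c(a)>c$. Choose a smooth $h$ with $0\le h\le\mathbf 1_{(0,1)}$ and $\int h>1-\varepsilon_0$. The twists occurring in $\mathcal W(k)$ are $O(K^{4a})$, and $4a<1/3$. By (W2), for $x\in[K,2K]$,
$$\sum_kh\Big(\frac{k-x}L\Big)\mathcal W(k)=\Big(\frac1{c(a)}+o(1)\Big)\sum_kh\Big(\frac{k-x}L\Big)+Z(x).$$
By (10.1) and Minkowski's inequality, $Z$ has root mean square
$$\ll K^\varepsilon\sum_{r_1,r_2\le K^{2a}}\frac1{\sqrt{r_1r_2}}\sum_{d\mid(r_1,r_2)}\frac{\sqrt{r_1r_2}}d\ll K^{4a+\varepsilon}.$$

Since $L\ge K^\alpha$, Chebyshev's inequality gives $Z(x)=o(L)$ outside a set of measure $O(K^{1-\eta})$. For the remaining $x$, (10.2) and Cauchy–Schwarz show that the mean of $p(k)$ over $x<k\le x+L$ is at least $c(a)-O(\varepsilon_0)$. On this interval $\#H_k\sim x/12$. So (a) follows for small $\varepsilon_0$.

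(b) By the last statement of (W2), the smooth mean of $\mathcal W(k)$ on the scale $K$ is $1/c(a)+o(1)$. Let $d$ be the upper density of the weights with $p(k)<y$. Use (10.2) and $p(k)\le1$, and let the smooth weight approach the indicator function of $(K,2K)$. Letting $\varepsilon_0\to0$ and $a\to25/174$, we obtain
$$\frac dy+1-d\le\frac1{1-(174/199)^3}<3.02 .$$
Hence $d\le2.02\,y/(1-y)$. ∎
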